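\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{Partial regularity and singular solutions for nonconvex fully nonlinear integro-differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Singular sets of viscosity solutions are studied for nonconvex integro-differential equations of any order $\sigma\in(1,2)$. The equations include all uniformly elliptic Isaacs equations with homogeneous kernels and all uniformly elliptic functions of finitely many operators with rough kernels. We prove that solutions are classical outside a set of Hausdorff dimension at most $n-\e$. We also construct non-classical solutions in every dimension $n\geq1$, with singular sets of dimension arbitrarily close to $n$.
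\end{abstract}

\section{Introduction}

Let $n\geq1$, $1<\sigma<2$ and $0<\lambda\leq\Lambda$. This paper concerns the equation
\begin{equation}\label{eq}
F(\LL u(x))=f(x)\quad\mbox{in }B_1,
\end{equation}
where $\LL u=(L_\omega u)_{\omega\in\Omega}$ is indexed by a probability space $(\Omega,\nu)$, and
\[
L_\omega u(x):=\int\delta(u,x,y)\,K_\omega(dy),\qquad \delta(u,x,y):=u(x+y)+u(x-y)-2u(x).
\]
The $K_\omega$ form a measurable family of symmetric measures on $\R^n\setminus\{0\}$ with
\begin{equation}\label{K}
K_\omega(\R^n\setminus B_r)\leq\frac{\Lambda}{r^{\sigma}}\quad(r>0),\qquad
\frac{\lambda\,dy}{|y|^{n+\sigma}}\leq\int_\Omega K_\omega(dy)\,d\nu\leq\frac{\Lambda\,dy}{|y|^{n+\sigma}}.
\end{equation}
The function $F:L^\infty(\Omega)\to\R$ is uniformly elliptic:
\begin{equation}\label{F1}
\lambda\int h\,d\nu\leq F(g+h)-F(g)\leq\Lambda\int h\,d\nu\qquad(h\geq0).
\end{equation}
We call $F$ \emph{uniformly differentiable} if there is a modulus $\varpi$ such that every $g$ admits a measurable $a_g:\Omega\to[\lambda,\Lambda]$ with
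\begin{equation}\label{F2}
\Big|F(g+h)-F(g)-\int a_gh\,d\nu\Big|\leq\varpi(\|h\|_\infty)\|h\|_\infty\quad\mbox{for all }h.
\end{equation}
No convexity is assumed. Constants depending only on $n,\sigma,\lambda,\Lambda$ are called universal.

There are two main examples. If $\Omega$ is finite, \eqref{eq} reads $F(L_1u,\dots,L_Nu)=f$, and the kernels may be any even measurable functions comparable to $|y|^{-n-\sigma}$. If $\Omega=S^{n-1}$ and $K_\omega$ is the measure $|t|^{-1-\sigma}dt$ on the line $\R\omega$, then \eqref{eq} includes all Isaacs equations with kernels $a_{ij}(y/|y|)|y|^{-n-\sigma}$, where the $a_{ij}$ lie between two positive constants.

Our first result bounds the size of the singular set.

\begin{thm}\label{main}
There are universal $\e,\alpha>0$ with the following property. Assume \eqref{K} and \eqref{F1}, and let $f$ be Lipschitz. Let $u\in C(\R^n)\cap L^\infty(\R^n)\cap W^{1,1}_{loc}(\R^n)$ be a viscosity solution of \eqref{eq} with
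\begin{equation}\label{tail}
\int_{\R^n}|Du|(1+|x|)^{-n-\sigma}dx<\infty.
\end{equation}

\noindent(i) For all $x\in B_1$ outside a set of Hausdorff dimension at most $n-\e$,
\[
u(x+y)=u(x)+Du(x)\cdot y+O(|y|^{\sigma+\alpha})\quad\mbox{as }y\to0.
\]
In particular, all the integrals $L_\omega u(x)$ converge absolutely.

\noindent(ii) If $F$ is uniformly differentiable, then $u\in C^{\sigma+\alpha}_{loc}(B_1\setminus\Sigma)$ for a relatively closed set $\Sigma$ of Hausdorff dimension at most $n-\e$.
\end{thm}

Our second result shows that singularities occur, and that $\e$ cannot be chosen independently of the ellipticity constants.

\begin{thm}\label{sing}
Let $n\geq1$, $1<\beta<\sigma<2$ and $\e>0$. There exist finitely many operators $L_1,\dots,L_N$ with even kernels comparable to $|y|^{-n-\sigma}$, a uniformly elliptic $F:\R^N\to\R$ with Lipschitz gradient, and a bounded Lipschitz viscosity solution of
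\[
F(L_1u,\dots,L_Nu)=0\quad\mbox{in }B_1
\]
with the following property. At every point $x$ of a subset of $B_1$ of dimension greater than $n-\e$, we have $\int|\delta(u,x,y)||y|^{-n-\sigma}dy=\infty$, and $u$ is not $C^{\beta'}$ at $x$ for any $\beta'>\beta$.
\end{thm}

The theory of Caffarelli and Silvestre \cite{CS09} gives $C^{1,\alpha}$ estimates for such equations. This makes solutions classical when $\sigma\leq1$. For concave equations, solutions are classical for every $\sigma$ by \cite{CS11,Se}. For nonconvex equations of order $\sigma>1$, to our knowledge, neither a non-classical solution nor a bound on the singular set was known; see \cite{FR} for an account of the theory.

For second order equations, non-classical solutions were found by Nadirashvili and Vl\u adu\c t \cite{NV}. None exist for $n\leq2$, in contrast with Theorem \ref{sing}. Armstrong, Silvestre and Smart \cite{ASS} proved the bound $n-\e$ when $DF$ is uniformly continuous, and Chu \cite{Chu} showed that it fails for merely Lipschitz $F$. The proof in \cite{ASS} combines Lin's $W^{2,\e}$ estimate \cite{L} with Savin's theorem on flat solutions \cite{Sa}. Yu \cite{Y1,Y2} obtained nonlocal versions of both tools. However, his $W^{\sigma,\e}$ estimate rests on the Aleksandrov-Bakelman-Pucci (ABP) estimate of Guillen and Schwab \cite{GS}, and is confined to the kernels $y^TAy|y|^{-n-\sigma-2}$. For general kernels, integral ABP estimates can fail \cite{JX}.

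Let us describe the proof of Theorem \ref{main}. One step parallels an argument of Kitano \cite{K}. The estimate of \cite{GS} contains the $L^\infty$ norm of the inhomogeneous term. Kitano observed that such an estimate still drives Caffarelli's cube iteration, because this norm only improves under rescaling. He used the resulting measure bounds to treat unbounded inhomogeneous terms.

We consider an unbounded term which the equation itself produces. If $v$ is a derivative of $u$, shifted to be positive, then $v^2$ is a subsolution with the inhomogeneous term
\[
\Gamma(v)(x):=\int_{\R^n}\frac{|v(x+y)-v(x)|^2}{|y|^{n+\sigma}}dy\in[0,\infty].
\]
A weak ABP estimate with $L^\infty$ dependence (Proposition \ref{BR}) shows that $\Gamma(v)$ is bounded on a set of definite measure. The cube iteration then gives an $L^\e$ bound for the pointwise $C^{\sigma/2}$ seminorm of $v$. This is a nonlocal analogue of Evans' $W^{1,\e}$ estimate \cite{E}. Since $1+\sigma/2>\sigma$, it can replace Lin's estimate in the scheme of \cite{ASS}.

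For Theorem \ref{sing} we build the solution first and the operator afterwards, as in \cite{NV}.

\begin{rem}
Condition \eqref{tail} allows $|Du|$ to grow like $\mathrm{dist}(x,\partial B_1)^{\kappa-1}$ with $\kappa>0$, as it does in Dirichlet problems. With rough kernels, merely bounded exterior data do not give $C^{\sigma+\alpha}$ estimates even for linear equations \cite{Se}. We also note that the finiteness of $\nu$ is essential in our proof. Theorem \ref{main} does not cover every operator that is elliptic in the sense of \cite{CS09}.
\end{rem}

\section{Preliminaries}

We write $Q_r$ for the open cube of side $r$ centered at $0$, and set $\rho:=2\sqrt n$ and $\T^n:=\R^n/\mathbb Z^n$. The operator with kernel $|y|^{-n-\sigma}$ is denoted by $L_0$. The extremal operators are
\[
\M^+v:=\int_\Omega\big(\Lambda(L_\omega v)^+-\lambda(L_\omega v)^-\big)d\nu=\sup_{\lambda\leq a\leq\Lambda}\int_\Omega a(\omega)L_\omega v\,d\nu
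\]
and $\M^-v:=-\M^+(-v)$. Each linear operator in the supremum has a kernel $k(y)|y|^{-n-\sigma}$ with $k$ even and $\lambda^2\leq k\leq\Lambda^2$. A dilation by $r$ replaces $K_\omega$ by $r^\sigma K_\omega(r\,\cdot)$. This preserves \eqref{K}, so all universal estimates apply to rescaled functions.

\begin{dfn}
A bounded continuous $u$ is a viscosity subsolution of \eqref{eq} if $F(\LL\varphi(x))\geq f(x)$ whenever $\varphi$ is bounded and continuous, is $C^2$ near $x\in B_1$, and satisfies $\varphi\geq u$ in $\R^n$ and $\varphi(x)=u(x)$. Supersolutions, solutions and inequalities for $\M^\pm$ are defined in the same way. We write $v\in S(C_0,U)$ if $v$ is bounded and continuous in $\R^n$, and $\M^+v\geq-C_0$ and $\M^-v\leq C_0$ in $U$.
\end{dfn}

For continuous functions this is equivalent to the definition in \cite{CS09}. We use the following known results.

\begin{lem}[{\cite[Lemma 4.2]{CC}}]\label{CZ}
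Let $0<\theta<1$, and let $A\subset B\subset Q_1$ be measurable with $|A|\leq\theta$. Suppose that $B$ contains the predecessor of every dyadic cube $Q$ with $|A\cap Q|>\theta|Q|$. Then $|A|\leq\theta|B|$.
\end{lem}

\begin{lem}\label{known}
There are universal $\bar\alpha>0$, $\gamma\in(0,1-\sigma/2]$ and $C$ such that:

\noindent(a) If $u$ solves \eqref{eq}, then $u(\cdot+h)-u\in S(\mathrm{Lip}(f)|h|,B_{1-|h|})$.

\noindent(b) If $v\in S(C_0,B_1)$, then $\|v\|_{C^{\bar\alpha}(B_{1/2})}\leq C\big(C_0+\int|v|(1+|y|)^{-n-\sigma}dy\big)$.

\noindent(c) If $L$ has kernel $k(y)|y|^{-n-\sigma}$ with $k$ even and $\lambda^2\leq k\leq\Lambda^2$, and $Lw=g$ in $B_1$ in the viscosity sense, then
\[
\|w\|_{C^{\sigma+\gamma}(B_{1/2})}\leq C\big(\|w\|_{C^\gamma(\R^n)}+\|g\|_{C^\gamma(B_1)}\big).
\]
\end{lem}

Part (a) is \cite[Theorem 5.9]{CS09}. Part (b) combines \cite[Theorem 12.1]{CS09} with \cite[Theorem 5.1]{CS11}. Part (c) is the linear case of \cite[Theorem 1.1]{Se}, applied to mollifications of $w$. From now on, $\alpha:=\gamma/2$.

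The next proposition is the weak ABP estimate, stated as the existence of a barrier. We regard it only as a tool. The passage to adjoint solutions goes back to \cite{FS}. Aleksandrov-type estimates beyond the reach of convex envelopes were recently obtained for kinetic equations in \cite{HZ,LM}.

\begin{prop}\label{BR}
For each $\e\in(0,1)$ there is $\mu\in(0,1)$, depending only on $\e$ and universal constants, with the following property. If $h\in C(\T^n)$, $0\leq h\leq1$ and $\int h\leq\mu$, then some $\phi\in C^\infty(\T^n)$ satisfies
\[
\phi\geq0,\qquad\int_{\T^n}\phi\leq C\e,\qquad\M^+\phi\leq\e-h,
\]
where $C$ is universal.
\end{prop}

\begin{proof}
Set $c_*:=\inf_\phi\max(\M^+\phi+h)\geq0$, where $\phi$ ranges over $C^\infty(\T^n)$. It suffices to prove $c_*<\e$. Indeed, we may then choose $\phi$ with $\M^+\phi\leq\e-h$ and $\min\phi=0$. At a minimum point, $\e\geq\M^+\phi\geq\lambda^2L_0\phi\geq C^{-1}\int\phi$.

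\emph{Step 1: duality.} The set of $g\in C(\T^n)$ such that $g\geq\M^+\phi+h$ for some $\phi$ is convex. It is disjoint from the open convex set $\{g:\max g<c_*\}$. Separating them gives a probability measure $m$ with $\int(\M^+\phi+h)dm\geq c_*$ for all $\phi$. By homogeneity,
\[
\int h\,dm\geq c_*,\qquad\int\M^+\phi\,dm\geq0.
\]
Thus the sublinear functional $\iint(\Lambda g^+-\lambda g^-)$ on $L^1(m\otimes\nu)$ is nonnegative on the subspace $\{\LL\phi\}$. By the Hahn-Banach theorem there is a measurable $a:\T^n\times\Omega\to[\lambda,\Lambda]$ with $\iint aL_\omega\phi\,dm\,d\nu=0$ for all $\phi$.

The semigroup $P_t=e^{tL_0}$ on $\T^n$ has a smooth positive convolution kernel. For $t>0$ put
\[
m_t:=P_tm,\qquad q^\omega_t:=P_t(a(\cdot,\omega)m),\qquad a_t^\omega:=q_t^\omega/m_t\in[\lambda,\Lambda].
\]
Since $P_t$ commutes with $L_\omega$,
\begin{equation}\label{adj}
\int_\Omega\int_{\T^n}q_t^\omega L_\omega\phi\,dx\,d\nu=0\quad\mbox{for all }\phi\in C^\infty(\T^n).
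\end{equation}

\emph{Step 2: entropy dissipation.} Write $\nabla_yg:=g(\cdot+y)-g$ and $\underline m:=\min\{m_t(x),m_t(x+y)\}$. Then
\[
I(t):=-\frac d{dt}\int m_t\log m_t=\iint\nabla_ym_t\,\nabla_y\log m_t\,\frac{dy\,dx}{|y|^{n+\sigma}}.
\]
We have $\nabla_yq_t^\omega=a^*\nabla_ym_t+\underline m\nabla_ya_t^\omega$, where $a^*$ is the value of $a^\omega_t$ at whichever of $x,x+y$ has the larger $m_t$. Also $\underline m(\nabla_y\log m_t)^2\leq\nabla_ym_t\nabla_y\log m_t$. Hence
\[
\nabla_yq_t^\omega\,\nabla_y\log m_t\geq\frac\lambda2\nabla_ym_t\,\nabla_y\log m_t-\frac1{2\lambda}\underline m(\nabla_ya_t^\omega)^2.
\]
By \eqref{adj} with $\phi=\log m_t$, the left side has integral zero against $dx\,K_\omega(dy)\,d\nu$. Therefore \eqref{K} gives
\begin{equation}\label{I1}
\lambda^3I(t)\leq\int_\Omega\iint\underline m(\nabla_ya_t^\omega)^2dx\,K_\omega(dy)\,d\nu.
\end{equation}

Fix $t,\omega$ and set $D(z):=\int m_t(\nabla_za_t^\omega)^2dx$. Inserting the point $x+z$ between $x$ and $x+y$, we get
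\[
\int\underline m(\nabla_ya_t^\omega)^2dx\leq2D(z)+2D(z-y).
\]
Averaging over $z\in B_{|y|}$ bounds the left side by $C|y|^{-n}\int_{B_{2|y|}}D$. By \eqref{K} and Fubini's theorem,
\[
\iint\underline m(\nabla_ya_t^\omega)^2dx\,K_\omega(dy)\leq C\int\frac{D(z)}{|z|^{n+\sigma}}dz.
\]
On the other hand,
\[
\frac d{dt}\int\frac{(q_t^\omega)^2}{m_t}=\int m_t\Big(2a_t^\omega L_0a_t^\omega-L_0\big((a_t^\omega)^2\big)\Big)=-2\int\frac{D(z)}{|z|^{n+\sigma}}dz,
\]
and $0\leq\int(q_t^\omega)^2/m_t\leq\Lambda^2$. Since $\nu(\Omega)=1$, \eqref{I1} yields $\int_0^\infty I\leq C$. As $m_t\to1$ uniformly for $t\to\infty$, we conclude that $\int m_t\log m_t\leq C$ for all $t>0$.

\emph{Step 3.} Let $s:=\log(1/\mu)$. By Jensen's inequality and $e^{sh}\leq1+e^sh$,
\[
s\int hm_t\leq\int m_t\log m_t+\log\int e^{sh}\leq C+\log2.
\]
Letting $t\to0$ gives $c_*\leq(C+\log2)/s$. This is less than $\e$ when $\mu$ is small.
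\end{proof}

\section{Proof of Theorem \ref{main}}

Set
\[
\Theta v(x):=\sup_{y\neq x}\frac{|v(y)-v(x)|}{|y-x|^{\sigma/2}}.
\]
The main estimate of this section is the following.

\begin{lem}\label{dist}
There are universal $C,\e_0>0$ such that, if $v\in S(1,B_\rho)$ and $|v|\leq1$ in $\R^n$, then
\[
|\{\Theta v>t\}\cap Q_1|\leq Ct^{-\e_0}\qquad(t>0).
\]
\end{lem}

We begin with a single step of the iteration.

\begin{lem}\label{step}
There are universal $M>1$ and $\mu\in(0,1)$ such that, if $v\in S(1,B_\rho)$ and $|v(y)|\leq(\rho+|y|)^{\sigma/2}$ in $\R^n$, then
\[
|\{\Theta v\leq M\}\cap Q_1|\geq\mu.
\]
\end{lem}

\begin{proof}
Truncate $v$ at the levels $\pm(3\rho)^{\sigma/2}$ and add a constant. We obtain a function $w$ with $1\leq w\leq C_1$ such that $w-v$ is constant in $B_{2\rho}$. By the growth condition, $w\in S(C_2,B_\rho)$. Here $C_1,C_2$ are universal.

Fix $\eta\in C_c^\infty(Q_1)$ and a universal $c_0>0$ with $\eta\leq0$, $\eta\leq-c_0$ in $Q_{1/2}$, and $\M^+\eta\leq1/2$. Take $\e\leq1/4$ with $2^nC\e\leq c_0/2$, where $C$ is from Proposition \ref{BR}, and let $\mu$ be the corresponding constant. Choose
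\[
A>\max\{2C_1^2/c_0,\,8C_1C_2\},\qquad M_1>(A+2C_1C_2)/(2\lambda^2).
\]
By Fatou's lemma, $E:=\{\Gamma(w)\leq M_1\}\cap\overline{Q_1}$ is compact. We claim that $|E|\geq\mu$.

Otherwise there is $h\in C(\T^n)$ with $0\leq h\leq1$, $h=1$ on $E$ and $\int h\leq\mu$. Let $\phi$ be given by Proposition \ref{BR}. Then $\phi\leq c_0/2$ at some point of $Q_{1/2}$, and there $w^2-A(\phi+\eta)>C_1^2$. Outside $Q_1$ this function is at most $C_1^2$. Hence it attains its global maximum $m_0$ at some $x\in Q_1$.

The smooth function $\psi:=(A(\phi+\eta)+m_0)^{1/2}$ touches $w$ from above at $x$. Take continuous $\psi_j$ with $w\leq\psi_j\leq\psi$, $\psi_j=\psi$ near $x$, and $\psi_j\to w$ pointwise. Since
\[
\delta(\psi_j^2,x,y)=2w(x)\delta(\psi_j,x,y)+(\nabla_y\psi_j(x))^2+(\nabla_{-y}\psi_j(x))^2,
\]
we have
\[
\M^+(\psi^2)(x)\geq\M^+(\psi_j^2)(x)\geq2w(x)\M^+\psi_j(x)+2\lambda^2\Gamma(\psi_j)(x).
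\]
Now $\M^+\psi_j(x)\geq-C_2$, so Fatou's lemma gives
\[
A\big(3/4-h(x)\big)\geq-2C_1C_2+2\lambda^2\Gamma(w)(x).
\]
If $x\in E$, this contradicts the choice of $A$. If $x\notin E$, it contradicts the choice of $M_1$. The claim follows.

Let $x\in E$, $0<r\leq1$ and $z(y):=r^{-\sigma/2}(w(x+ry)-w(x))$. Then $z\in S(C_2,B_1)$ and $\int z^2|y|^{-n-\sigma}dy\leq M_1$. The Cauchy-Schwarz inequality and Lemma \ref{known}(b) give $|z|\leq C$ in $B_{1/2}$. Thus $|v(y)-v(x)|\leq C|y-x|^{\sigma/2}$ for $|y-x|<1/2$. For the remaining $y$ this follows from the growth condition. Hence $\Theta v\leq M$ on $E$ for a universal $M$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{dist}]
Let $A_0:=Q_1$ and $A_k:=\{\Theta v>M^k\}\cap Q_1$ for $k\geq1$. It suffices to show $|A_k|\leq(1-\mu)|A_{k-1}|$. For $k=1$ this is Lemma \ref{step}, which also gives $|A_k|\leq1-\mu$ for all $k\geq1$.

Let $k\geq2$, and let $Q=x^*+Q_s$ be a dyadic cube whose predecessor contains a point $\bar x\notin A_{k-1}$. The function
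\[
\tilde v(y):=\frac{v(x^*+sy)-v(\bar x)}{s^{\sigma/2}M^{k-1}}
\]
satisfies $|\tilde v(y)|\leq(\rho+|y|)^{\sigma/2}$ and belongs to $S(s^{\sigma/2}M^{1-k},B_\rho)\subset S(1,B_\rho)$. Moreover, $\Theta\tilde v(y)=M^{1-k}\Theta v(x^*+sy)$. Lemma \ref{step} gives $|A_k\cap Q|\leq(1-\mu)|Q|$, and Lemma \ref{CZ} completes the proof.
\end{proof}

We now turn to the solution $u$ of Theorem \ref{main}. By covering and scaling, we may assume that the equation holds in $B_{9\rho}$ and prove the assertions in $Q_{1/2}$. In the rest of this section, $C$ may depend on $u$ and $f$.

By \eqref{tail} and Lemma \ref{known}(a),(b), the difference quotients of $u$ are bounded in $C^{\bar\alpha}(B_{6\rho})$. Take $\zeta\in C_c^\infty(B_{6\rho})$ with $\zeta=1$ in $B_{4\rho}$, and set $\tilde u:=\zeta u\in C^1_c(\R^n)$. By \eqref{K} and \eqref{tail}, the map $e:=\LL(u-\tilde u)$ is Lipschitz from $B_{3\rho}$ to $L^1(\Omega)$. Hence, with $G(x,g):=F(g+e(x))-f(x)$,
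\begin{equation}\label{G}
G(x,\LL\tilde u(x))=0\ \mbox{ in }B_{3\rho},\qquad|G(x,g)-G(x',g)|\leq C|x-x'|.
\end{equation}
For the same reason,
\begin{equation}\label{diff}
\tilde u(\cdot+h)-\tilde u\in S(C|h|,B_{2\rho})\qquad(|h|\leq1).
\end{equation}
Letting $h\to0$ gives $\partial_i\tilde u\in S(C,B_{2\rho})$. By Lemma \ref{dist},
\begin{equation}\label{Du}
|\{\Theta(D\tilde u)>t\}\cap Q_1|\leq Ct^{-\e_0}.
\end{equation}

For part (ii) we need a statement of Savin's type, which we prove by the blow-up method of \cite{Se}. Set
\[
E(x,R):=\inf_{\ell\ \mathrm{affine}}[\tilde u-\ell]_{C^\gamma(B_R(x))}.
\]
Recall that $\sigma+\alpha-\gamma=\sigma-\alpha$.

\begin{lem}\label{flat}
Assume \eqref{F2}. There is $\delta_0>0$ with the following property. Let $x\in Q_1$, $A\geq1$ and $Ar^\alpha\leq\delta_0$. If $E(x,R)\leq AR^{\sigma-\alpha}$ for all $R\geq r$, then this holds for all $R>0$.
\end{lem}

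\begin{proof}
It suffices to obtain the inequality for $R\geq r/2$, since we can then iterate. Suppose that this fails along a sequence $x_j,r_j,A_j$ with $\e_j:=A_jr_j^\alpha\to0$. Let $\ell_j$ be optimal for $E(x_j,r_j)$, with $\ell_j(x_j)=\tilde u(x_j)$, and put
\[
w_j(x):=\frac{(\tilde u-\ell_j)(x_j+r_jx)}{A_jr_j^{\sigma+\alpha}}.
\]
The optimal slopes for $w_j$ in $B_R$ and $B_{2R}$ differ by at most $CR^{\sigma+\alpha-1}$ when $R\geq1$. Summing over dyadic radii, and using the failure of the conclusion, we get
\begin{equation}\label{wj}
[w_j]_{C^\gamma(B_R)}\leq CR^{\sigma-\alpha}\quad(R\geq1),\qquad\inf_\ell[w_j-\ell]_{C^\gamma(B_1)}\geq\frac14.
\end{equation}
By \eqref{diff}, \eqref{wj} and Lemma \ref{known}(b), the functions $|h|^{-\gamma}(w_j(\cdot+h)-w_j)$, $0<|h|\leq1$, are bounded in $C^{\bar\alpha}_{loc}$. So $w_j$ is bounded in $C^{\gamma'}_{loc}$ for some $\gamma'>\gamma$; see \cite[Lemma 5.6]{CC}. A subsequence converges in $C^\gamma_{loc}$ to a function $w$, which is not affine.

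Fix $R\geq1$. Let $\zeta_R$ be a standard cutoff, equal to $1$ in $B_{2R}$ and supported in $B_{3R}$. Let $\LL^j$ be the rescaled operators, and set
\[
b_j:=(1-\zeta_R)w_j,\qquad g_j:=\e_j\LL^jb_j(0),\qquad e_j(x):=\LL^jb_j(x)-\LL^jb_j(0).
\]
These are well defined because each $w_j$ has at most linear growth. By \eqref{K} and \eqref{wj},
\[
\|e_j(x)-e_j(x')\|_{L^\infty(\Omega)}\leq CR^{-\alpha}|x-x'|^\gamma\qquad(x,x'\in B_R).
\]
Let $a_j$ be the derivative of $G(x_j,\cdot)$ at $g_j$ given by \eqref{F2}, and put
\[
L^j:=\int a_jL^j_\omega\,d\nu,\qquad\bar e_j:=\int a_je_j\,d\nu,\qquad c_j:=G(x_j,g_j)/\e_j.
\]

Let $\varphi$ be smooth and bounded, with bounded derivatives. If $\zeta_Rw_j-\varphi$ has a global maximum at $x\in B_R$, then \eqref{G} gives
\[
G\big(x_j+r_jx,\ g_j+\e_j(\LL^j\varphi(x)+e_j(x))\big)\geq0.
\]
Divide by $\e_j$ and use \eqref{F2} and $r_j/\e_j\to0$. We obtain
\[
L^j\varphi(x)+\bar e_j(x)+c_j\geq-o(1).
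\]
The reverse inequality holds at global minima. Testing with bumps of height $\pm CR^{\sigma+\alpha}$ supported in $B_R$ shows that $|c_j|\leq CR^\alpha$ for large $j$.

Along a subsequence, $\bar e_j+c_j$ converges uniformly and the kernels of $L^j$ converge weakly-$*$. Thus $L(\zeta_Rw)=g$ in $B_R$ in the viscosity sense, where $L$ is as in Lemma \ref{known}(c), $|g|\leq CR^\alpha$ and $[g]_{C^\gamma}\leq CR^{-\alpha}$. Rescaling that estimate and using \eqref{wj}, we find
\[
[w]_{C^{\sigma+\gamma}(B_{R/2})}\leq CR^{-\alpha}.
\]
Letting $R\to\infty$ shows that $w$ is affine, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\e:=\alpha\e_0/2$, where we may assume $\e_0<1$. For $r<1/4$, set
\[
\Sigma_r:=\{x\in Q_{1/2}:\Theta(D\tilde u)>r^{-\alpha/2}\mbox{ throughout }B_r(x)\}.
\]
By \eqref{Du}, a maximal disjoint family of balls $B_r(x)$ with $x\in\Sigma_r$ has at most $Cr^{\e-n}$ members. So $\Sigma_r$ is covered by $Cr^{\e-n}$ balls of radius $2r$. Hence $\Sigma^*:=\limsup_k\Sigma_{2^{-k}}$ has Hausdorff dimension at most $n-\e$.

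Let $x\in Q_{1/2}\setminus\Sigma^*$. For all small dyadic $r$, the ball $B_r(x)$ contains a point where $\Theta(D\tilde u)\leq r^{-\alpha/2}$. Thus the oscillation of $Du$ in $B_r(x)$ is at most $Cr^{(\sigma-\alpha)/2}$. Since $1+(\sigma-\alpha)/2\geq\sigma+\alpha$, this proves (i).

For the same $x$ and $r$, and for $x'\in B_r(x)$ and $r\leq R\leq1$, we have
\[
E(x',R)\leq Cr^{-\alpha/2}R^{1+\sigma/2-\gamma}\leq Cr^{-\alpha/2}R^{\sigma-\alpha}.
\]
The last bound also holds for $R\geq1$, because $\tilde u\in C^1_c$. For small $r$, Lemma \ref{flat} applies with $A=Cr^{-\alpha/2}$ at every $x'\in B_r(x)$. Hence $u$ is within $AR^{\sigma+\alpha}$ of an affine function on $B_R(x')$, for all such $x'$ and all $R\leq1$. This means that $u$ is $C^{\sigma+\alpha}$ near $x$. The points having no such neighborhood form a relatively closed subset of $\Sigma^*$, which proves (ii).
\end{proof}

\section{Proof of Theorem \ref{sing}}

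We work in dimension one until the last paragraph. Fix an integer $J$ with
\[
J(\sigma-\beta)\geq4,\qquad J(2-\sigma)\geq7.
\]
Let $R$ be large, and set $T:=R^{\sigma-\beta}$ and $B:=10(2J+4)+5$. Constants $C$ are independent of $R$, constants $C_R$ may depend on it, and $o(1)$ refers to $R\to\infty$.

We write $s=(X,c)\in\R\times\R^J$ and use the maximum norm for $s$ and $c$. Let $p_1,\dots,p_{2J+4}$ be the functions $\pm1$, $\pm X$ and the coordinates of $\pm c$. Take $\chi\in C_c^\infty(-5,5)$ equal to $1$ on $[-4,4]$, and set
\[
U_0(X,c):=\sum_i\chi(X-10i)\,p_i(X-10i,c).
\]
This function vanishes unless $5<X<B$. Let $D:=(4B/R)\mathbb Z\cap[-1,1]$, and let $P$ be the cyclic shift of coordinates in $\R^J$. For $d\in D$ define
\[
\Phi_d(X,c):=\big(R(X-d),\ T^{-1/2}Pc+d\,e_1\big),
\]
where $e_1$ is the first basis vector. These maps preserve $\{|c|\leq2\}$, and we work on this set. Put
\[
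U_{k+1}:=U_0+R^{-\beta}\sum_{d\in D}U_k\circ\Phi_d.
\]
By induction, $U_k$ is supported in $\{-2\leq X\leq B\}$, and the terms of the sum have disjoint supports in $\{|X|\leq2\}$. The recursion therefore contracts the $C^1$ norm by the factor $CR^{1-\beta}$. So $U_k\to U=U_0+V$ in $C^1$, with
\begin{equation}\label{UV}
\|U\|_{C^1}\leq C,\qquad\|V\|_{C^1}\leq CR^{1-\beta},\qquad|V|\leq CR^{-\beta}.
\end{equation}
Our solution is $u(x):=U(x,0)$.

For $x\in(-3,3)$ let $s_0:=(x,0)$. If $s_j=(X_j,c_j)$ is defined and $|X_j-d|\leq3/R$ for some $d\in D$, set $d_{j+1}:=d$ and $s_{j+1}:=\Phi_d(s_j)$. Let $k(x)$ be the last index for which $s_j$ is defined. The set $\Ca:=\{k=\infty\}$ is the self-similar Cantor set of all sums $\sum_{j\geq1}R^{1-j}d_j$ with $d_j\in D$. Both $\Ca$ and $\Ca\cap(-1,1)$ have dimension
\[
\log\#D/\log R=1-o(1).
\]
By induction, using the spacing of $D$,
\begin{equation}\label{self}
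u(x+R^{-j}y)=R^{-\beta j}U(X_j+y,c_j)\qquad(j\leq k(x),\ |y|\leq2B).
\end{equation}
The function $U-U_m$ is supported where some composition of $m$ maps $\Phi_d$ has first coordinate in $[-2,2]$. Hence, for $m=1,2$,
\begin{equation}\label{trunc}
U(X_k+y,c_k)=U_m(X_k+y,c_k)\quad\mbox{if }k\leq k(x)<k+m,\ |y|\leq R^{-m}.
\end{equation}
In particular $u$ is smooth in $I:=(-3,3)\setminus\Ca$.

Fix an even probability density $\kappa\in C_c^\infty(-1,1)$, and define
\[
\Pi_{j,i}w(x):=R^{\sigma j}\int\delta\big(w,x,R^{-j}(10i+y)\big)\kappa(y)\,dy,\qquad
\tilde L_{r,i}:=\sum_{\substack{j\geq0\\ j\equiv r\ (\mathrm{mod}\ J)}}\Pi_{j,i}.
\]
There are $N:=J(2J+4)$ operators $\tilde L_{r,i}$. Their kernels are even and nonnegative, with $m$-th derivatives bounded by $C_m|y|^{-1-\sigma-m}$. By \eqref{self},
\begin{equation}\label{read}
\Pi_{j,i}u(x)=T^j\big(p_i(s_j)-2V(s_j)\big)\qquad(j\leq k(x)).
\end{equation}
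So these operators read off the position $X_j$ and the vector $c_j$, which records the digits of $x$.

Let $x,x'\in I$, and mark the data of $x'$ by primes. Put $\rho_j:=|s_j-s_j'|$ and
\[
\varrho:=\begin{cases}T^k\rho_k,\ \ k:=\min\{k(x),k(x')\},&\mbox{if }|k(x)-k(x')|\leq1,\\
T^k,\ \ k:=\max\{k(x),k(x')\},&\mbox{otherwise.}\end{cases}
\]

\begin{lem}\label{pair}
Let $R$ be large, $x,x'\in I$ and $g:=u(x+\cdot)-u(x'+\cdot)$. Then
\[
\max_{r,i}\tilde L_{r,i}\,g(0)\geq\frac\varrho2,\qquad\int\frac{|\delta(g,0,y)|}{|y|^{1+\sigma}}dy\leq C_R\,\varrho.
\]
\end{lem}

\begin{proof}
Suppose first that $|k(x)-k(x')|\leq1$. The first coordinate of $c_j$ is within $2T^{-J/2}\leq2R^{-2}$ of $d_j$. Distinct digits differ by at least $4B/R$. Hence $|d_j-d_j'|\leq2\rho_j$, and inverting $\Phi_d$ gives $\rho_{j-1}\leq3T^{1/2}\rho_j$. We record
\begin{equation}\label{back}
|d_j-d_j'|\leq2\rho_j\quad(1\leq j\leq k),\qquad T^j\rho_j\leq(3T^{-1/2})^{k-j}\varrho\quad(0\leq j\leq k).
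\end{equation}
By \eqref{UV}, \eqref{self}, \eqref{trunc} and $\|U_2\|_{C^3}\leq CR^6$,
\begin{align}
|g(y)|&\leq CR^{-\beta j}\rho_j&&(j\leq k,\ |y|\leq2BR^{-j}),\label{g0}\\
|g''(y)|&\leq CR^6R^{(2-\beta)k}\rho_k&&(|y|\leq R^{-k-2}).\label{g2}
\end{align}
For $j=0$, \eqref{g0} holds for all $y$. Splitting the integral at the radii $R^{-j}$ and using \eqref{back} proves the second assertion.

For the first, choose $i$ with $p_i(s_k)-p_i(s_k')=\rho_k$. By \eqref{read} and \eqref{UV}, $\Pi_{k,i}g(0)=(1+o(1))\varrho$. By \eqref{g0}, \eqref{back} and \eqref{g2},
\[
\sum_{j<k}|\Pi_{j,i}g(0)|\leq CT^{-1/2}\varrho,\qquad\sum_{j\geq k+J}|\Pi_{j,i}g(0)|\leq CR^{6-J(2-\sigma)}\varrho.
\]
Thus $\tilde L_{k,i}g(0)=(1+o(1))\varrho$.

Suppose next that $k=k(x)\geq k'+2$, where $k':=k(x')$. The estimates above apply to $u(x+\cdot)$ alone, with every $\rho_j$ replaced by $1$. They give
\[
\tilde L_{k,i}u(x)=T^k\big(p_i(s_k)+o(1)\big),\qquad\int\frac{|\delta(u,x,y)|}{|y|^{1+\sigma}}dy\leq C_RT^k.
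\]
The integral bound holds at $x'$ as well.

At $x'$ we have $|\Pi_{j,i}u(x')|\leq CT^j$ for $j\leq k'$, by \eqref{read}. The same holds for $j=k'+1$, by \eqref{self} at level $k'$, since $|U|=|V|\leq CR^{-\beta}$ on $\{|X|\leq4\}$. For $j\geq k'+2$, we use \eqref{trunc} with $m=1$ and $|\partial_X^2U_1|\leq CR^{2-\beta}$ to get
\[
|\Pi_{j,i}u(x')|\leq CT^{k'+1}R^{-(2-\sigma)(j-k'-1)}.
\]
Hence $|\tilde L_{k,i}u(x')|\leq CT^{k-1}$. Taking $p_i=\pm1$, we obtain $\tilde L_{k,i}g(0)=(\pm1+o(1))T^k$. Both signs occur, so the case with $x$ and $x'$ exchanged is covered too.
\end{proof}

We now fix $R$ so that Lemma \ref{pair} holds, $|V|\leq1/4$ and $\dim\Ca>1-\e$. From here on all constants may depend on $R$, and $\R^N$ carries the Euclidean norm. Let $L_1,\dots,L_N$ be the operators $\tilde L_{r,i}+(4C_R)^{-1}L_0$. Their kernels are comparable to $|y|^{-1-\sigma}$. For $H:=(L_1u,\dots,L_Nu):I\to\R^N$, Lemma \ref{pair} gives
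\begin{equation}\label{hyp}
\max_l\big(H_l(x)-H_l(x')\big)\geq\varrho/4\geq C^{-1}|H(x)-H(x')|.
\end{equation}

\begin{lem}\label{ext}
There are $\Lambda_1>1$ and $F:\R^N\to\R$ such that $DF$ is Lipschitz, $DF$ takes values in $\A:=[1/2,\Lambda_1]^N$, and $F\circ H=0$ in $I$.
\end{lem}

\begin{proof}
\emph{Step 1: tangent planes.} Let $x\in I$ and $k=k(x)$. By \eqref{self} and \eqref{trunc}, we have $|u(x+y)|\leq C(R^{-k}+|y|)^\beta$ for all $y$, and $|u^{(m)}|\leq C_mR^{(m-\beta)k}$ within distance $R^{-k-2}$ of $x$. Split $u$ by a cutoff at that scale, and differentiate the kernels in the outer part. This gives
\begin{equation}\label{H2}
|H''|\leq CT^kR^{2k}\quad\mbox{within distance }R^{-k-2}/4\mbox{ of }x.
\end{equation}
Points $x'$ close to $x$ have $k(x')\in\{k-1,k\}$ and the same digits as $x$. Letting $x'\to x$ from both sides in \eqref{hyp}, we find that $|H'(x)|\geq C^{-1}T^kR^k$. We also find that the positive and negative parts $\tau^\pm$ of $\tau:=H'(x)/|H'(x)|$ have norm at least $C^{-1}$. With $\mathbf 1:=(1,\dots,1)$, the vector
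\[
a(x):=\mathbf 1+\frac{\mathbf 1\cdot\tau^-}{|\tau^+|^2}\,\tau^++\frac{\mathbf 1\cdot\tau^+}{|\tau^-|^2}\,\tau^-
\]
satisfies $a(x)\cdot H'(x)=0$. It is a Lipschitz function of $\tau$, and its entries lie in $[1,C]$.

Write $\Delta:=H(x')-H(x)$, and suppose that $|\Delta|\leq c_1$ for a small constant $c_1$. Then $\varrho\leq4|\Delta|<1$, so $|k(x)-k(x')|\leq1$. By \eqref{back}, the digits agree up to $k=\min\{k(x),k(x')\}$. Hence $|x-x'|=\varrho\,T^{-k}R^{-k}$, and \eqref{H2} yields
\begin{equation}\label{whit}
|a(x)-a(x')|\leq C_3|\Delta|,\qquad|a(x)\cdot\Delta|\leq C_3|\Delta|^2.
\end{equation}
Decrease $c_1$ so that $c_1(C_3+1)\leq1/2$. By \eqref{hyp}, we can choose $\Lambda_1$ so large that $a(x)\in[1,\Lambda_1-1]^N$ and $\max_{b\in\A}b\cdot\Delta\geq|\Delta|$ for all $x,x'\in I$.

We claim that, for a small $\theta>0$, every pair $x,x'\in I$ admits $b\in\A$ with
\begin{equation}\label{b}
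b\cdot\Delta\geq\theta\big(|b-a(x)|^2+|b-a(x')|^2\big).
\end{equation}
If $|\Delta|\leq c_1$, take $b=a(x)+(C_3+1)\Delta$ and use \eqref{whit}. Otherwise take $b$ with $b\cdot\Delta\geq c_1$ and use the boundedness of $\A$.

\emph{Step 2: extension.} Define
\begin{align*}
F^+(\xi)&:=\inf_{x\in I}\max_{b\in\A}\big\{b\cdot(\xi-H(x))-\theta|b-a(x)|^2\big\},\\
F^-(\xi)&:=\sup_{x\in I}\min_{b\in\A}\big\{b\cdot(\xi-H(x))+\theta|b-a(x)|^2\big\}.
\end{align*}
By \eqref{b}, $F^-\leq F^+$, so both are finite. Also $F^+\leq0\leq F^-$ on $H(I)$, so both vanish there. The inner maxima and minima have gradients in $\A$, with Lipschitz constant $1/(2\theta)$. Thus $F^+$ is semiconcave, $F^-$ is semiconvex, and
\begin{equation}\label{ell}
F^\pm(\xi+\eta)-F^\pm(\xi)\leq\max_{b\in\A}b\cdot\eta.
\end{equation}

We insert a $C^{1,1}$ function between them by the Lasry-Lions method \cite{LL}, following \cite{Be}. Let $\mathcal T_t$ and $\mathcal T^t$ denote inf- and sup-convolution with penalty $|\xi|^2/(2t)$. One always has $\mathcal T_{2t}=\mathcal T_t\mathcal T_t$ and $\mathcal T^t\mathcal T_tg\leq g\leq\mathcal T_t\mathcal T^tg$. For small $t$, semiconvexity and semiconcavity give $\mathcal T^t\mathcal T_tF^-=F^-$ and $\mathcal T_t\mathcal T^tF^+=F^+$. Hence $F^-\leq\mathcal T_t\mathcal T^tF^-\leq F^+$, and
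\[
F:=\mathcal T^t\mathcal T_{2t}\mathcal T^tF^-
\]
also lies between $F^-$ and $F^+$. Its gradient is Lipschitz by \cite{LL}. These convolutions preserve \eqref{ell}, so $DF\in\A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sing}]
In $I$ the function $u$ is smooth and solves the equation classically, hence in the viscosity sense. Let $x\in\Ca$. By \eqref{read} with $p_i=\pm1$, there are indices $i_\pm$ such that
\[
\pm\Pi_{j,i_\pm}u(x)\geq T^j/2\quad\mbox{for all }j.
\]
So $\delta(u,x,y)$ takes values at least $R^{-\beta j}/2$, and values at most $-R^{-\beta j}/2$, on $\{|y|\leq BR^{-j}\}$. Therefore no $C^2$ function touches $u$ at $x$ from either side, and $u$ is a viscosity solution in $(-3,3)$. The same bounds show that $u$ is not $C^{\beta'}$ at $x$ for $\beta'>\beta$. Since $|\Pi_{j,i}u(x)|\leq C\int|\delta(u,x,y)||y|^{-1-\sigma}dy$, this integral diverges. This proves the theorem for $n=1$.

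For $n\geq2$, write the kernel of $L_l$ as $k_l(t)|t|^{-1-\sigma}$. Use the kernels $c_{n,\sigma}k_l(y_1)|y|^{-n-\sigma}$, where $c_{n,\sigma}\int_{\R^{n-1}}|y|^{-n-\sigma}dy_2\cdots dy_n=|y_1|^{-1-\sigma}$. They act on functions of $x_1$ as the one-dimensional operators do. Hence $u(x_1)$ solves the equation with the same $F$, and it is singular on $\Ca\times\R^{n-1}$.
\end{proof}

\end{document}
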